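\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{{\rm(\theenumi)}}

\newcommand{\Cs}{$C^*$-al\-ge\-bra}
\newcommand{\RR}{\mathrm{RR}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\QT}{\mathrm{QT}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\id}[1]{\langle #1\rangle}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The real rank of pure $C^*$-algebras}
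\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We compute the real rank of every pure \Cs{} $A$, hence of every
purely infinite and every $\cZ$-stable \Cs, without assuming simplicity,
separability or exactness. The real rank is at most one. It is zero if and only
if $K_0(A)\to K_0(A/I)$ is surjective for all ideals $I$ and the Cuntz semigroup
of $A$ is algebraic. The last condition can be replaced by one on the primitive
ideal space and the pairing of $K_0$ with quasitraces. This extends the theorem
of Pasnicu and R\o rdam on separable purely infinite \Cs s. As an application,
$A\otimes\cZ$ has real rank zero whenever $A$ has real rank zero and no
elementary subquotients.
\end{abstract}

\section{Introduction}

\noindent The real rank of Brown and Pedersen, \cite{BP}, is a non-commutative
covering dimension. A unital \Cs{} $A$ has $\RR(A)\le n$ if every $(n+1)$-tuple
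of self-adjoint elements is a limit of self-adjoint tuples whose sum of squares
is invertible; in the non-unital case one passes to the unitization. The real
rank can be arbitrarily large even for simple AH-algebras, \cite{Vil}. For
algebras with good comparison and divisibility properties one expects it to be
small, and to be determined by $K$-theory, ideals and traces. Such algebras are
called \emph{pure}, \cite{Win,APTV}. They include all purely infinite \Cs s and
all \Cs s that absorb the Jiang--Su algebra $\cZ$.

The simple case is understood. Simple purely infinite \Cs s have real rank zero
by a theorem of Zhang, \cite{Zh}. R\o rdam showed in \cite{R04} that a finite,
simple, unital, $\cZ$-stable \Cs{} has stable rank one, hence real rank at most
one, and that in the exact case its real rank is zero precisely when $K_0$ has
dense image in the affine functions on the trace simplex. Lin extended the
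statement about stable rank to finite, simple, $\sigma$-unital pure \Cs s,
\cite{Lin}.

For non-simple algebras there are two criteria for real rank zero, at opposite
ends of the theory. Coward, Elliott and Ivanescu proved that a \Cs{} of stable
rank one has real rank zero exactly when its Cuntz semigroup is algebraic,
\cite{CEI}. Pasnicu and R\o rdam proved in \cite[Theorem~4.2]{PR} that a
separable purely infinite \Cs{} $A$ has real rank zero exactly when $\Prim(A)$
has a basis of compact-open sets and $A$ is \emph{$K_0$-liftable}, that is,
$K_0(A)\to K_0(A/I)$ is onto for each ideal $I$. By \cite{ER,NTV} it is enough
here that $A$ be weakly purely infinite. Neither criterion covers an algebra in
which finite and infinite subquotients are mixed. Nor does \cite{PR} say what the
real rank is when it is not zero. The bound $\RR(A)\le1$ is known for stable
algebras, \cite{BE}, for $C_0(X)\otimes B$ with $B$ simple and purely infinite,
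\cite{NOP}, and for purely infinite algebras with finitely many ideals,
\cite[Lemma~6.1]{Th2}, the last by Thiel's work on extensions, \cite{Th1}.

Our main result, Theorem~\ref{thm:main}, determines the real rank of all pure
\Cs s. It is either zero or one, and it is zero if and only if the algebra is
$K_0$-liftable and its Cuntz semigroup is algebraic. This characterization of
real rank zero needs only strict comparison. For pure algebras we also give a
version in terms of ideals, $K_0$ and quasitraces, which contains the criteria of
\cite{PR} and \cite{R04} as special cases. It answers a question of Antoine,
Perera and Petzka, \cite{APP}, on the real rank of $A\otimes\cZ$.

The proof of the real rank zero criterion follows the plan of \cite{PR}: lift a
spectral projection from a quotient by a compact ideal, and cover what is left by
a projection in that ideal. Pure infiniteness is replaced by a procedure that
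removes projections from a positive element until the remainder is small. This is
done in Section~\ref{sec:proj}, where we also recall the notions involved.
Section~\ref{sec:lift} treats the lifting. Section~\ref{sec:one}, which uses
different ideas, proves the bound $\RR(A)\le 1$. The main result and its
corollaries are in Section~\ref{sec:main}.

Ideals are closed and two-sided. We write $\id{a}$ for the ideal and $\her(a)$ for
the hereditary sub-\Cs{} generated by a positive element $a$, and $a^{\oplus n}$
for the direct sum of $n$ copies of $a$. The algebra $\widetilde A$ is obtained
by adjoining a unit to $A$, also when $A$ is unital. No algebra is assumed to be
separable.

\section{Projections in \Cs s with strict comparison}\label{sec:proj}

\noindent In this section we show that, in the presence of comparison and of
sufficiently many projections, a positive element can be covered by a projection
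at the cost of an arbitrarily small amount of extra room. We first recall the
terminology.

\begin{remark}[Cuntz comparison]\label{rem:cuntz}
For positive $a,b$ in $A\otimes\cK$, the relation $a\precsim b$ means that $a$ is
a limit of elements $x^*bx$. The following standard facts, see \cite{R92,KR}, will
be used freely. If $\|a-b\|<\ep$, then $(a-\ep)_+\precsim b$. If $x\le y$ are
self-adjoint, then $x_+\precsim y_+$. One has $a+b\precsim a\oplus b$, with
equivalence if $ab=0$. If $a\in\id b$ and $\ep>0$, then
$(a-\ep)_+\precsim b^{\oplus N}$ for some $N$. If $a\precsim b$ and $\ep>0$, then
there is $z$ with
\begin{equation}\label{eq:z1}
z^*z=(a-\ep)_+,\qquad zz^*\in\her(b),
\end{equation}
and there is also a contraction $z$ with
\begin{equation}\label{eq:z2}
z^*z\in\her(a),\qquad z^*z(a-\ep)_+=(a-\ep)_+,\qquad zz^*\in\her(b).
\end{equation}
In particular, a projection $p\precsim b$ is Murray--von Neumann equivalent to a
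projection in $\her(b)$.
\end{remark}

\begin{remark}[Pure \Cs s]\label{rem:pure}
The Cuntz semigroup $\Cu(A)$ consists of the Cuntz classes $[a]$ of positive
elements in $A\otimes\cK$. One writes $x\ll[a]$ if $x\le[(a-\ep)_+]$ for some
$\ep>0$, and calls $x$ \emph{compact} if $x\ll x$. The semigroup is
\emph{algebraic} if every element is the supremum of an increasing sequence of
compact elements; equivalently, if there always is a compact element between
$[(a-\ep)_+]$ and $[a]$. It is \emph{almost unperforated} if $(k+1)x\le ky$
implies $x\le y$; this is the same as strict comparison. It is \emph{almost
divisible} if for all $x'\ll x$ and $n\ge1$ there is $y$ with $ny\le x$ and
$x'\le(n+1)y$. The algebra $A$ is \emph{pure} if $\Cu(A)$ is almost unperforated
and almost divisible.

All $\cZ$-stable \Cs s are pure, see \cite{R04} and \cite[Proposition~5.2]{APTV}.
So are purely infinite \Cs s, since there $[a]\le[b]$ whenever $a\in\id b$,
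\cite{KR}. Pureness passes to hereditary sub-\Cs s. It passes to quotients as
well, because the order in $\Cu(A/I)$ is that of $\Cu(A)$ modulo $\Cu(I)$,
\cite{CRS}.
\end{remark}

\begin{remark}[Quasitraces]\label{rem:qt}
For a unital \Cs{} $C$, let $\QT(C)$ be the compact convex, possibly empty, set of
normalized $2$-quasitraces. These extend to matrix algebras over $C$, and they are
norm continuous and linear on commutative subalgebras. The formula
$d_\tau(a)=\lim_n\tau(a^{1/n})$ identifies $\QT(C)$ with the set of functionals
$\lambda$ on $\Cu(C)$ with $\lambda([1])=1$; see \cite{BH,ERS}. We shall use
\cite[Theorem~5.2.18]{APT}: if $x,y\in\Cu(C)$, if $x$ lies in the ideal generated
by $y$, and if $\lambda(x)<\lambda(y)$ for all functionals with $\lambda(y)=1$,
then for each $x'\ll x$ there is $k$ with $(k+1)x'\le ky$.
\end{remark}

\begin{remark}[Compact ideals]\label{rem:compact}
As in \cite[Remark~2.2]{PR}, an ideal is called compact if it corresponds to a
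compact-open subset of $\Prim(A)$. Ideals generated by finitely many projections
are compact. The space $\Prim(A)$ has a basis of compact-open sets if and only if
each ideal is the closure of the directed union of the compact ideals inside it.
In that case, for all $a\ge0$ and $\ep>0$, there is a compact ideal $I$ with
$(a-\ep)_+\in I\subseteq\id a$.
\end{remark}

\noindent Comparison and divisibility will be used in the following forms.

\begin{lemma}\label{lm:comp}
Let $C$ be a unital \Cs{} and $J$ an ideal in $C$ with $\Cu(J)$ almost
unperforated. Let $x$ be a positive matrix over $J$ and $y$ a full positive matrix
over $C$. If $d_\tau(x)<d_\tau(y)$ for all $\tau\in\QT(C)$, then $x\precsim y$.
\end{lemma}

\begin{proof}
Each of $[1]$ and $[y]$ is below a multiple of the other, so every functional with
$\lambda([y])=1$ is a positive multiple of some $d_\tau$. Let $\ep>0$. By
Remark~\ref{rem:qt} and \eqref{eq:z1} there are $k$ and $z$ with
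$z^*z=(x-\ep)_+^{\oplus(k+1)}$ and $zz^*\in M_k(\her(y))$. The entries of $z$ lie
in $J$. Let $y_0\in\her(y)$ be the sum of the $k$ diagonal blocks of $zz^*$. Then
$zz^*\le k\,y_0^{\oplus k}$, so $(k+1)[(x-\ep)_+]\le k[y_0]$ in $\Cu(J)$. Hence
$(x-\ep)_+\precsim y_0\precsim y$.
\end{proof}

\begin{lemma}\label{lm:div}
Suppose that $\Cu(A)$ is almost divisible. Let $c\in A$ be positive, $\ep>0$ and
$n\ge1$. Then $\her(c)$ contains pairwise orthogonal, Cuntz equivalent, positive
contractions $h_1,\dots,h_n$ and a positive element $h_0$ such that $h_1h_0=h_0$
and $(c-\ep)_+\precsim h_0^{\oplus(n+1)}$.
\end{lemma}

\begin{proof}
Take $w$ with $n[w]\le[c]$ and $[(c-\ep/2)_+]\le(n+1)[w]$. Then
$(c-\ep)_+\precsim(w-2\delta)_+^{\oplus(n+1)}$ for some $\delta>0$. By
\eqref{eq:z1} there are $z_1,\dots,z_n$ with $z_i^*z_j=\delta_{ij}(w-\delta)_+$
and $c_i:=z_iz_i^*\in\her(c)$. Put $h_i=\min(c_i/\delta,1)$ and
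$h_0=(c_1-\delta)_+$.
\end{proof}

\noindent We consider two ways for a \Cs{} to have many projections.

\begin{definition}\label{def:P}
A \Cs{} $A$ has \emph{property} (PC) if for each positive $a\in A\otimes\cK$ and
each $\ep>0$ there is a projection $p\in A\otimes\cK$ with
$(a-\ep)_+\precsim p\precsim a$.

It has \emph{property} (PT) if $\Prim(A)$ has a basis of compact-open sets and
each non-zero compact ideal in $A\otimes\cK$ is generated by a projection $f$ such
that, with $C=f(A\otimes\cK)f$, the image of $K_0(C)$ is uniformly dense in the
space $\Aff(\QT(C))$ of continuous real affine functions. The density condition is
void if $\QT(C)=\emptyset$.
\end{definition}

\begin{lemma}\label{lm:necessary}
If $\RR(A)=0$, then $A$ has {\rm(PC)}, and so $\Cu(A)$ is algebraic. If in
addition $\Cu(A)$ is almost divisible, then $A$ has {\rm(PT)}.
\end{lemma}

\begin{proof}
By \cite{BP} we may assume that $A$ is stable, and every hereditary sub-\Cs{} has
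an approximate unit of projections. This gives (PC). It also shows that ideals are
generated by their projections. Hence $\Prim(A)$ has a basis of compact-open sets,
and by stability each compact ideal is generated by one projection $f$.

Put $C=fAf$ and $\hat a(\tau)=\tau(a)$, and let $G$ be the closure of the image of
$K_0(C)$ in $\Aff(\QT(C))$. For a projection $p\in C$ and $n\ge1$,
Lemma~\ref{lm:div} and (PC) give a projection $r\in C$ with
$n[r]\le[p]\le(n+1)[r]$. Then $\|\lfloor tn\rfloor\hat r-t\hat p\|\le(t+1)/n$ for
$t>0$, so $\mathbb R\hat p\subseteq G$. Self-adjoint elements with finite spectrum
are dense, so $G$ contains $\hat a$ for all self-adjoint $a\in C$. The span of
these functions contains the constants and separates points, and is therefore
dense in $\Aff(\QT(C))$.
\end{proof}

\begin{lemma}\label{lm:PT}
Let $A$ be a stable pure \Cs{} with {\rm(PT)} and let $I$ be a compact ideal in
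$A$. Let $x,y\in I$ be positive with $y$ full in $I$, and let $\ep>0$. Then there
is a projection $p$, full in $I$, with $(x-\ep)_+\precsim p\precsim x\oplus y$.
\end{lemma}

\begin{proof}
We may assume $I\ne0$. Let $f$ and $C$ be as in Definition~\ref{def:P}. Small
cut-downs of $y$ are still full in $I$. Using \eqref{eq:z1} and decreasing $\ep$,
we may therefore assume that $x$ and $y$ are matrices over $C$. As $y$ is full,
there is $\gamma>0$ with $d_\tau(y)\ge\gamma$ for all $\tau\in\QT(C)$. By
Lemma~\ref{lm:div} there is a full positive $h\in C$ with $d_\tau(h)\le\gamma/4$
for all $\tau$. Put $g=\min(2x/\ep,1)$, so that
$d_\tau((x-\ep/2)_+)\le\tau(g)\le d_\tau(x)$. Choose projections $q,q'$ over $C$
with
\[
\tau(g)+\gamma/4<\tau(q)-\tau(q')<\tau(g)+\gamma,\qquad\tau\in\QT(C).
\]
After adding $f$ to both, we may assume that $q$ is full. Lemma~\ref{lm:comp}
gives $q'\oplus(x-\ep/2)_+\oplus h\precsim q$. Apply \eqref{eq:z1} with a
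tolerance $\delta<\min(\ep/2,1)$ so small that $(h-\delta)_+$ is full. We obtain a
subprojection $q''$ of $q$, equivalent to $q'$, such that $p=q-q''$ satisfies
$(x-\ep)_+\oplus(h-\delta)_+\precsim p$. So $p$ is full. Finally
$\tau(p)<\tau(g)+\gamma\le d_\tau(x\oplus y)$ for all $\tau$, whence
$p\precsim x\oplus y$ by Lemma~\ref{lm:comp}.
\end{proof}

\noindent The next lemma is a version of \cite[Lemma~3.6]{PR} in which the
projection need not be properly infinite.

\begin{lemma}\label{lm:cover}
Let $c$ be a positive element and $t$ a projection with $ct=0$ and $c\precsim t$.
For each $\delta>0$ there is a projection $p\in\her(c+t)$ with
$p(c-\delta)_+=(c-\delta)_+$.
\end{lemma}

\begin{proof}
Put $m=(c-\delta)_+$. By \eqref{eq:z2} there is a contraction $z$ with $tz=z$,
$z^*z\in\her(c)$ and $z^*zm=m$. Then $zt=0$, so $v=z^*+(t-zz^*)^{1/2}$ satisfies
$v^*v=t$. The projection $p=vv^*$ lies in $\her(c+t)$, and
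$pm=vzm=z^*zm+z(1-z^*z)^{1/2}m=m$.
\end{proof}

\begin{proposition}\label{prop:room}
Let $A$ be a stable \Cs. Suppose that either {\rm(a)} $\Cu(A)$ is almost
unperforated and $A$ has {\rm(PC)}, or {\rm(b)} $A$ is pure and has {\rm(PT)}.
\begin{enumerate}
\item For each positive $a\in A$ and $\ep>0$ there is a projection $e\in\her(a)$
with $(a-\ep)_+\in\id e$.
\item Let $e\in A$ be a projection, let $c\in\id e$ be positive with $ce=0$, and
let $\ep>0$. Then there are projections $s\le e$ and $p\in\her(c+s)$ such that
\[
\|(1-p)c(1-p)\|<\ep,\qquad \id{e-s}=\id e.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i). This is clear in case (a). In case (b), take a compact ideal $I=\id f$, with
$f$ a projection, such that $(a-\ep)_+\in I\subseteq\id a$. Write
$f=\sum_iz_i^*az_i$ with $z_i=z_if$. The element
$y=\sum_ia^{1/2}z_iz_i^*a^{1/2}$ of $\her(a)$ generates $I$. Now use
Lemma~\ref{lm:PT} with $x=0$.

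(ii). Put $I=\id e$ and $c_0=(c-\ep/2)_+$. We first choose an integer $k$ and
pairwise orthogonal subprojections $s_1,\dots,s_k$ of $e$.

In case (a), take $N\ge1$ with $[c_0]\le N[e]$, and put $k=2N+2$ and $s_j=0$.

In case (b), Lemma~\ref{lm:div} and Lemma~\ref{lm:PT} (with $x=0$) show that a
projection which is full in $I$ has any finite number of pairwise orthogonal
subprojections which are full in $I$. Take three such subprojections
$e_0,e_1,e_2$ of $e$. Take $N$ with $[c_0]+[e]\le N[e_0]$, put $k=N+1$, and take
$k$ such subprojections $s_1,\dots,s_k$ of $e_1$.

Fix $0<\delta<\ep/(2k+2)$. For $j=1,\dots,k$ in turn, use (PC), respectively
Lemma~\ref{lm:PT}, to choose a projection $p_j\in\her(c_{j-1}+s_j)$ with
$(c_{j-1}-\delta)_+\precsim p_j$, and put
\[
c_j=(1-p_j)(c_{j-1}-\delta)_+(1-p_j).
\]
By induction, $p_1,\dots,p_j,c_j$ are pairwise orthogonal elements of
$\her(c_0+s_1+\dots+s_j)$. Moreover $c_j\precsim c_{j-1}$ and $c_j\precsim p_j$.
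With $P=p_1+\dots+p_k$ we have
\[
\|c_k-(1-P)c(1-P)\|\le\ep/2+k\delta .
\]

In case (a), $p_k\precsim c_{k-1}\precsim p_j$ for all $j<k$. Hence
$(N+1)\cdot2[p_k]\le[P]\le[c_0]\le N[e]$, and so $2[p_k]\le[e]$. Let $s$ be one of
two orthogonal subprojections of $e$ that are equivalent to $p_k$, and put $t=s$.

In case (b), $(N+1)[c_k]\le[P]\le[c_0]+[e]\le N[e_0]$, so $c_k\precsim e_0$. Put
$s=e_0+e_1$ and $t=e_0$.

In both cases $e-s$ is full in $I$, the projection $t$ is orthogonal to $P$ and to
$c_k$, and $c_k\precsim t$. Lemma~\ref{lm:cover} gives a projection
$p'\in\her(c_k+t)$ with $\|(1-p')c_k(1-p')\|\le\delta$. Then $p=P+p'$ is a
projection in $\her(c+s)$, and $\|(1-p)c(1-p)\|\le\ep/2+(k+1)\delta<\ep$.
\end{proof}

\section{Lifting projections from quotients}\label{sec:lift}

\noindent We show here that $K_0$-liftability allows projections to be lifted,
first when many copies of a full projection of the ideal are available, and then
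when only a part of one copy is. Our definition of $K_0$-liftability agrees with
\cite[Definition~3.1]{PR}, by the observation of Brown recorded there. It holds
for $A$ if and only if it holds for $A\otimes\cK$. Throughout the section, $e$ is
a projection and $\pi$ denotes the quotient mapping by $I=\id e$ and its matrix
amplifications.

\begin{lemma}\label{lm:move}
Let $B$ be a unital \Cs{} containing $e$. Let $p\in M_m(B)$ be a projection, and
let $x\in M_{n,m}(B)$ satisfy $\pi(x^*x)=\pi(p)$. Then, for some $N$, there is a
projection $p'\in\her(xx^*\oplus e^{\oplus N})$ with $\pi(p')=\pi(xx^*)\oplus0$.
\end{lemma}

\begin{proof}
Multiplying $x$ on the right by $p$ and by a function of $px^*xp$, we may assume
that $x=xp$ and $\|x\|\le1$. Then $p-x^*x$ is a positive element of $M_m(I)$. So
there is $z\in M_{N,m}(B)$ with $z=e^{\oplus N}zp$ and $\|p-x^*x-z^*z\|<1$. For
the column $w=\binom xz$, the element $w^*w$ is invertible in $pM_m(B)p$ and
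$\pi(w^*w)=\pi(p)$. Put $p'=w(w^*w)^{-1}w^*$.
\end{proof}

\begin{lemma}\label{lm:biglift}
Let $A$ be a $K_0$-liftable \Cs{} containing $e$, and let $b\in A$ be a positive
element such that $\pi(b)$ is a projection. Then, for some $N$, there is a
projection $P\in\her(b\oplus e^{\oplus N})$ with $\pi(P)=\pi(b)\oplus0$.
\end{lemma}

\begin{proof}
The map $K_0(\widetilde A)\to K_0(\widetilde A/I)$ is onto. Hence there are
projections $P_1,P_2$ over $\widetilde A$ such that $\pi(P_1)$ is the sum of
orthogonal projections $r_1$ and $r_2$, equivalent to $\pi(b)$ and to $\pi(P_2)$
respectively. Lift a partial isometry from $\pi(P_2)$ to $r_2$ to an element
$x=P_1x$. Lemma~\ref{lm:move} gives a projection $Q\le P_1\oplus e^{\oplus M}$
with $\pi(Q)=r_2\oplus0$. Put $P_3=(P_1\oplus e^{\oplus M})-Q$. Then $\pi(P_3)$ is
equivalent to $\pi(b)$. Let the row $w$ lift a partial isometry from $\pi(P_3)$ to
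$\pi(b)$, and apply Lemma~\ref{lm:move} to $P_3$ and $bw$.
\end{proof}

\noindent Brown and Ciuperca showed in \cite{BCi} that compact elements of
$\Cu(A)$ are classes of projections when $A$ is stably finite. The same holds when
$A$ is $K_0$-liftable. The proof uses the scaling elements of Blackadar and Cuntz,
\cite{BC}, much as in \cite[Proposition~2.7]{PR}.

\begin{proposition}\label{prop:compact}
If $A$ is $K_0$-liftable, then every compact element of $\Cu(A)$ is the class of a
projection. In particular, if $\Cu(A)$ is also algebraic, then $A$ has {\rm(PC)}.
\end{proposition}

\begin{proof}
We may assume that $A$ is stable. If $[a]$ is compact, then
$a\precsim(a-4\delta)_+$ for some $\delta>0$. By \eqref{eq:z2} there is a
contraction $z\in\her(a)$ such that $z^*z$ is a unit for $\her((a-\delta)_+)$ and
$zz^*\in\her((a-4\delta)_+)$. Then $v=z+(1-z^*z)^{1/2}$ is an isometry in
$1+\her(a)$, and $e=1-vv^*$ is a projection in $\her(a)$. The element
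$vav^*\in\her(a)$ is orthogonal to $e$. Thus $a\oplus e\precsim a$, and so
$a\oplus e^{\oplus N}\precsim a$ for all $N$.

Let $b=\varphi(a)$, where $\varphi$ is $0$ on $[0,2\delta]$, is $1$ on
$[3\delta,\infty)$, and is linear in between. Then $v^*(b-b^2)=0$, so
$b-b^2\in I=\id e$. Let $P$ be as in Lemma~\ref{lm:biglift}, and put
$d=(b\oplus0)-P$, a matrix over $I$. We have
$(b\oplus0)-1/2\le P+(|d|-1/4)_+$, and $(|d|-1/4)_+\precsim e^{\oplus M}$ for some
$M$. Therefore
\[
a\precsim(a-4\delta)_+\precsim(b-1/2)_+\precsim P\oplus e^{\oplus M}
\precsim a\oplus e^{\oplus(N+M)}\precsim a .\qedhere
\]
\end{proof}

\noindent The method in the next proof goes back to \cite[Lemma~3.13]{BP} and
\cite[Lemma~3.7]{PR}.

\begin{proposition}\label{prop:lift}
Let $A$ be $K_0$-liftable and satisfy the hypotheses of
Proposition~\ref{prop:room}. Let $e\in A$ be a projection, and let $b\in A$ be a
positive element such that $be=0$ and $\pi(b)$ is a projection. Then there are
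projections $s\le e$ and $p\in\her(b+s)$ with $\pi(p)=\pi(b)$ and $\id{e-s}=I$.
\end{proposition}

\begin{proof}
Take $P\in M_{N+1}(A)$ from Lemma~\ref{lm:biglift}, and view $A$ as the upper left
corner of $M_{N+1}(A)$. Then $Pe=0$. Put $E=0\oplus1_N$. The positive element
$d=PEP$ lies in $M_{N+1}(I)$ and is orthogonal to $e$. Apply
Proposition~\ref{prop:room}~(ii) in $M_{N+1}(A)\cong A$. It gives projections
$s\le e$ and $r\in\her(d+s)$ such that $\id{e-s}=I$ and $\|(1-r)d(1-r)\|<1/25$.

Now $r\le P+s$, so $P'=P+s-r$ is a projection in
$\her((b+s)\oplus e^{\oplus N})$, and $\pi(P')=\pi(P)$. Since $sE=0$ and $P'r=0$,
we have $\|EP'\|^2=\|P'dP'\|<1/25$. The element $x=(1-E)P'(1-E)$ of $\her(b+s)$
therefore satisfies $\|x-P'\|<2/5$, and $\pi(x)=\pi(b)$. So $1/2$ is not in the
spectrum of $x$, and we can take $p=1_{[1/2,\infty)}(x)$.
\end{proof}

\section{Separating the kernels of two self-adjoint elements}\label{sec:one}

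\noindent We now prove that pure \Cs s have real rank at most one. A positive
element in a unital \Cs{} is invertible if and only if it has no non-zero null
vector in any representation. The task is therefore to perturb two self-adjoint
elements so that their kernels never meet. We first make both kernels small with
respect to all quasitraces. The common complement of the kernels is then large,
except in a quotient that has no quasitraces, and that quotient is treated
directly. Finally one kernel is tilted into the common complement. The use of
spare room in this last step is familiar from the case of stable algebras,
\cite{BE}.

For $\delta>0$ put $g_\delta(t)=(1-|t|/\delta)_+$, $t\in\mathbb R$. For
self-adjoint $a\in\widetilde A$ put
\[
m(a)=\inf_{\delta>0}\ \sup_{\tau\in\QT(\widetilde A)}d_\tau(g_\delta(a))\in[0,1].
\]
Note that $g_\delta(a)\in A$ for small $\delta$ when $a\notin A$.

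\begin{lemma}\label{lm:small}
If $\Cu(A)$ is almost divisible, then the set $U$ of self-adjoint
$a\in\widetilde A\setminus A$ with $m(a)<1/4$ is open and dense among the
self-adjoint elements of $\widetilde A$.
\end{lemma}

\begin{proof}
If $\|g_\delta(a')-g_\delta(a)\|<1/2$, then $g_{\delta/2}(a')\precsim g_\delta(a)$.
Hence $U$ is open. For density it suffices to prove the following claim, and to
apply it finitely many times: if $a\notin A$ and $m(a)<\mu$, then there are
self-adjoint $a'\in a+A$, arbitrarily close to $a$, with $m(a')\le11\mu/12$.

Take any $\delta>0$ so small that $g_\delta(a)\in A$ and
$d_\tau(g_\delta(a))\le\mu$ for all $\tau$. Put $H=\her(g_\delta(a))$. By
Lemma~\ref{lm:div} there are positive $h,h_0\in H$ with
\[
\|h\|\le1,\qquad hh_0=h_0,\qquad 4[h]\le[g_\delta(a)],\qquad
[g_{\delta/2}(a)]\le5[h_0].
\]
Put $a'=(1-h)a(1-h)+\delta h$. As $\|ah\|\le\delta$, we have $\|a'-a\|\le4\delta$.

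Let $0<\gamma\le\delta$. The algebra $H$ is an ideal in $C^*(1,a)+H$ and contains
$a'-a$ and $g_\gamma(a)$. So $g_\gamma(a')\in H$. Moreover $a'h_0=\delta h_0$, so
$g_\gamma(a')h_0=0$. Thus
\begin{equation}\label{eq:first}
d_\tau(g_\gamma(a'))+d_\tau(h_0)\le\mu .
\end{equation}

Next put $y=g_{\delta/2}(a)+h^2+ah^2a$, and let $\xi$ be a null vector of
$a'^2+y$ in some representation. From $h\xi=ha\xi=0$ we get $a\xi=a'\xi=0$, whence
$\xi=g_{\delta/2}(a)\xi=0$. So $a'^2+y$ is invertible, and $a'^2+y\ge2\gamma^2$ for
small $\gamma$. Then $g_\gamma(a')\,y\,g_\gamma(a')\ge\gamma^2g_\gamma(a')^2$, so
that $g_\gamma(a')\precsim y\precsim g_{\delta/2}(a)\oplus h\oplus h$. Thus
\begin{equation}\label{eq:second}
d_\tau(g_\gamma(a'))\le5d_\tau(h_0)+\mu/2 .
\end{equation}
Adding five times \eqref{eq:first} to \eqref{eq:second} gives
$6\,d_\tau(g_\gamma(a'))\le11\mu/2$ for all $\tau$, which proves the claim.
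\end{proof}

\noindent In the next lemma we must prevent cancellation in all irreducible
representations at once. Problems of that kind are also at the heart of the recent
proof that pure infiniteness implies strong pure infiniteness, \cite{OAI}. We do
not use that result.

\begin{lemma}\label{lm:range}
Let $D$ be a non-zero unital pure \Cs{} with $\QT(D)=\emptyset$. Let $b\in D$ be
self-adjoint, let $\rho\in D$ be an isometry, and let $\ep>0$. Then there is a
self-adjoint $b'\in D$ with $\|b'-b\|\le3\ep$ such that $\rho D\cap b'D$ contains
an isometry.
\end{lemma}

\begin{proof}
Choose $\theta>0$ with $2\theta^{1/2}(1+\|b\|/\ep)<1$, and then $M>0$ with
$M\ep\theta^2/4>1+1/(2\theta)$. Put $w=\ep\theta$ and
\[
f(t)=\frac{t}{t^2+w^2},\qquad k(t)=1-tf(t)=\frac{w^2}{t^2+w^2}.
\]
Then $|f|\le1/(2w)$, $0\le k\le1$ and $|tk(t)|\le w/2$. Put $c=\rho^*k(b)\rho$.
Apply Lemma~\ref{lm:div} to $(c-\theta)_+$, with tolerance $\theta$ and $n=2$, and
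write $h=h_1$. Define
\[
u=f(b)\rho+Mk(b)\rho hc,\qquad v=\rho-bu=k(b)\rho-Mbk(b)\rho hc .
\]
The element $u^*\rho=\rho^*f(b)\rho+Mchc$ is self-adjoint, and hence so is $u^*v$.

We claim that in each irreducible representation $\sigma$ of $D$ there is a vector
$\zeta$ with $\|v\zeta\|<\ep\|u\zeta\|$. (We omit $\sigma$ when acting on
vectors.)

Suppose first that $\|\sigma(c)\|>2\theta$. Then $\sigma(h_0)\ne0$, so
$\|\sigma(h)\|=1$. Since $h\in\her((c-\theta)_+)$, we have
$\|\sigma(hc)\|=\|\sigma(ch)\|\ge\theta$. Take a unit vector $\zeta$ such that
$\zeta'=hc\zeta$ has norm at least $\theta/2$. From
$(c\zeta'\mid\zeta')\ge\theta\|\zeta'\|^2$ we get
$\|k(b)\rho\zeta'\|\ge\theta\|\zeta'\|$. Hence
\[
\ep\|u\zeta\|-\|v\zeta\|\ \ge\ \ep M\theta\|\zeta'\|-\frac{\ep}{2w}-1-\frac{Mw}{2}\|\zeta'\|
\ \ge\ \frac{M\ep\theta^2}{4}-\frac1{2\theta}-1\ >\ 0 .
\]

Suppose next that $\|\sigma(c)\|\le2\theta$, so that
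$\|\sigma(k(b)\rho)\|\le(2\theta)^{1/2}$. The operator $\sigma(h)$ is not
invertible, being orthogonal and Cuntz equivalent to $\sigma(h_2)$. So
$\sigma(hc)$ is not bounded below: otherwise the self-adjoint operator
$\sigma(c)$, and then also $\sigma(h)$, would be invertible. Hence there is a unit
vector $\zeta$ with $\|v\zeta\|<2\theta^{1/2}$. If $\|v\zeta\|\ge\ep\|u\zeta\|$,
then
\[
1=\|\rho\zeta\|\le\|v\zeta\|+\|b\|\|u\zeta\|\le(1+\|b\|/\ep)\|v\zeta\|<1,
\]
which is absurd. This proves the claim.

Put $X=\ep^2u^*u-v^*v$. By the claim, $X_+$ is full. As $\QT(D)=\emptyset$,
Lemma~\ref{lm:comp} gives $1\precsim X_+^3=X_+XX_+$. So $z^*Xz=1$ for some
$z\in D$, and in particular $|uz|$ is invertible. Put $z_1=z|uz|^{-1}$, $u_1=uz_1$
and $v_1=vz_1$. Then $u_1$ is an isometry, $\|v_1\|\le\ep$, and $u_1^*v_1$ is
self-adjoint. The element
\[
y=v_1u_1^*+u_1v_1^*-u_1(u_1^*v_1)u_1^*
\]
is self-adjoint, has norm at most $3\ep$, and satisfies $yu_1=v_1$. With $b'=b+y$
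we get $b'u_1=(bu+v)z_1=\rho z_1$. Since $uz_1$ is an isometry, $|z_1|$ is
invertible, and $\rho z_1|z_1|^{-1}$ is an isometry in $\rho D\cap b'D$.
\end{proof}

\begin{proposition}\label{prop:one}
Every pure \Cs{} has real rank at most one.
\end{proposition}

\begin{proof}
Let $A$ be pure and put $B=\widetilde A$. By Lemma~\ref{lm:small} it suffices to
approximate a given pair $a,b\in U$ by self-adjoint pairs whose sum of squares is
invertible. Fix $0<t<1$ and put $\theta=t^2/16$. Choose $\delta>0$ such that
$d_\tau(g_\delta(a))$ and $d_\tau(g_\delta(b))$ are at most $1/4$ for all
$\tau\in\QT(B)$. Put
\[
R=\big(\theta/2-g_\delta(a)-g_\delta(b)\big)_+ .
\]
The element $R+g_\delta(a)+g_\delta(b)$ is invertible, so $d_\tau(R)\ge1/2$ for
all $\tau\in\QT(B)$.

We first show that there are $a',b'\in U$, within distance $t$ of $a,b$, such that
for all small $\gamma>0$ the element
\[
R'=\big(\theta-g_\gamma(a')-g_\gamma(b')\big)_+
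\]
is full in $B$ and satisfies $R\precsim R'$. If $a',b'$ are close enough to $a,b$,
then they lie in $U$ and
$\|g_\delta(a')-g_\delta(a)\|+\|g_\delta(b')-g_\delta(b)\|\le\theta/2$. For
$\gamma\le\delta$ this gives
\[
\theta/2-g_\delta(a)-g_\delta(b)\le\theta-g_\gamma(a')-g_\gamma(b'),
\]
and so $R\precsim R'$. It remains to arrange that the image of $R'$ is full in
$D=B/\id R$, and we may assume that $D\ne0$. Let $\pi\colon B\to D$ be the
quotient mapping.

Since $d_\tau(R)\ge1/2$ for all $\tau$, we have $\QT(D)=\emptyset$. For the same
reason the character of $B$ with kernel $A$ does not vanish on $R$. So $D$ is a
quotient of $A$, and is pure. Apply Lemma~\ref{lm:range} to $\pi(a)$ and the
isometry $1$, and then to $\pi(b)$ and the resulting isometry. Lifting the two
perturbations, we find self-adjoint $a',b'\in B$, as close to $a,b$ as we like,
and an isometry $r\in\pi(a')D\cap\pi(b')D$. If $r=\pi(a')x$, then
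$\|\pi(g_\gamma(a'))r\|\le\gamma\|x\|$, and similarly for $b'$. Hence
$r^*\pi(R')r\ge\theta/2$ for small $\gamma$, and $\pi(R')$ is full, as required.

Take $\gamma$ so small that, in addition, $g_\gamma(b')\in A$ and
$d_\tau(g_\gamma(b'))\le1/4$ for all $\tau$. As $d_\tau(R')\ge1/2$,
Lemma~\ref{lm:comp} gives $g_\gamma(b')\precsim R'$. By \eqref{eq:z2} there is a
contraction $v\in B$ such that $v^*v$ is a unit for $(g_\gamma(b')-1/2)_+$ and
$vv^*\in\her(R')$. The latter implies
$v^*(g_\gamma(a')+g_\gamma(b'))v\le\theta$, so
\[
\|v^*g_\gamma(a')\|\le t/4,\qquad\|v^*g_\gamma(b')\|\le t/4 .
\]
Put $a''=(1+tv)^*a'(1+tv)$. Then $\|a''-a'\|\le3t\|a'\|$.

Suppose that, in some representation, a unit vector $\xi$ is annihilated by both
$a''$ and $b'$. Then $g_\gamma(b')\xi=\xi$, so $v^*v\xi=\xi$ and
$\|v^*\xi\|\le t/4$. As $1+tv$ is invertible, the vector $\xi'=(1+tv)\xi$ is
annihilated by $a'$. Hence $g_\gamma(a')\xi'=\xi'$ and $\|v^*\xi'\|\le t/2$. But
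$t\xi=v^*\xi'-v^*\xi$, so $t\le3t/4$, a contradiction. Thus $a''^2+b'^2$ is
invertible. Since $t$ was arbitrary, the proof is complete.
\end{proof}

\section{The main result}\label{sec:main}

\noindent We can now assemble the pieces.

\begin{theorem}\label{thm:main}
Let $A$ be a \Cs{} whose Cuntz semigroup is almost unperforated. The following
conditions are equivalent:
\begin{enumerate}
\item $\RR(A)=0$.
\item $A$ is $K_0$-liftable and $\Cu(A)$ is algebraic.
\end{enumerate}
If $A$ is pure, then they are also equivalent to:
\begin{enumerate}\setcounter{enumi}{2}
\item $A$ is $K_0$-liftable and has property {\rm(PT)} of Definition~\ref{def:P}.
\end{enumerate}
If $A$ is pure and these conditions fail, then $\RR(A)=1$.
\end{theorem}

\begin{proof}
The last statement is Proposition~\ref{prop:one}. Algebras of real rank zero are
$K_0$-liftable, by \cite{BP}; see the discussion after
\cite[Definition~3.1]{PR}. So Lemma~\ref{lm:necessary} shows that (i) implies
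(ii), and also (iii) when $A$ is pure.

Assume (ii), or that $A$ is pure and satisfies (iii). None of the conditions
changes if $A$ is replaced by $A\otimes\cK$, so we may assume that $A$ is stable.
In view of Proposition~\ref{prop:compact}, the hypotheses of
Proposition~\ref{prop:room} are satisfied. By \cite[Theorem~2.6]{BP} it suffices
to show that hereditary sub-\Cs s of $A$ have approximate units of projections.
For this it is enough to find, for each positive contraction $a\in A$ and each
$\ep>0$, a projection $p\in\her(a)$ with $\|(1-p)a(1-p)\|\le2\ep$.

Let $\varphi\ge0$ be a continuous function that vanishes outside $(0,\ep)$ and
equals $1$ on $[\ep/3,2\ep/3]$. By Proposition~\ref{prop:room}~(i) there is a
projection $e\in\her(\varphi(a))$ such that $I=\id e$ contains
$(\varphi(a)-1/2)_+$. Let $\pi\colon A\to A/I$ be the quotient mapping. The
spectrum of $\pi(a)$ does not meet $[\ep/3,2\ep/3]$. Let $\psi\ge0$ be continuous,
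equal to $0$ on $[0,\ep/3]$ and to $1$ on $[2\ep/3,\infty)$, and put
\[
b=(1-e)\psi(a)(1-e),\qquad c_0=(a-\ep)_+ .
\]
Both elements lie in $\her(a)$ and are orthogonal to $e$, and $\pi(b)$ is a
projection that acts as a unit on $\pi(c_0)$.

Proposition~\ref{prop:lift} provides projections $s\le e$ and $p_1\in\her(b+s)$
such that $\pi(p_1)=\pi(b)$ and $e'=e-s$ is full in $I$. The element
$c=(1-p_1)c_0(1-p_1)$ belongs to $I$. The projection $e'$ is orthogonal to $p_1$
and to $c_0$, and hence to $c$. By Proposition~\ref{prop:room}~(ii) there is a
projection $p_2\in\her(c+e')$ with $\|(1-p_2)c(1-p_2)\|<\ep$. It is orthogonal to
$p_1$, so $p=p_1+p_2$ is a projection in $\her(a)$, and
\[
\|(1-p)a(1-p)\|\le\ep+\|(1-p)c_0(1-p)\|=\ep+\|(1-p_2)c(1-p_2)\|<2\ep .\qedhere
\]
\end{proof}

\noindent A simple \Cs{} is $K_0$-liftable. So Theorem~\ref{thm:main} and the
proof of Lemma~\ref{lm:necessary} show that a simple unital pure \Cs{} has real
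rank zero if and only if $K_0(A)$ has dense image in $\Aff(\QT(A))$. This recovers
the criterion of \cite{R04}, without any use of stable rank one. In the purely
infinite case we obtain \cite[Theorem~4.2]{PR} without separability, together with
the value of the real rank in all remaining cases.

\begin{corollary}\label{cor:pi}
Let $A$ be any purely infinite \Cs. Then $\RR(A)=0$ if $A$ is $K_0$-liftable and
$\Prim(A)$ has a basis of compact-open sets, and $\RR(A)=1$ otherwise.
\end{corollary}

\begin{proof}
The algebra $A$ is pure, so by Theorem~\ref{thm:main} we only need to see that
$\Cu(A)$ is algebraic when $\Prim(A)$ has a basis of compact-open sets. Let
$a\in A\otimes\cK$ be positive, and take a compact ideal $I$ with
$(a-\ep)_+\in I\subseteq\id a$. By compactness, $I=\id y=\id{(y-\delta)_+}$ for
some $y\ge0$ and $\delta>0$. As $A\otimes\cK$ is purely infinite, $[y]$ is compact
and $(a-\ep)_+\precsim y\precsim a$.
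\end{proof}

\noindent Antoine, Perera and Petzka asked in \cite{APP} whether $A\otimes\cZ$ has
real rank zero when $A$ has real rank zero and no elementary subquotients. The
answer is yes.

\begin{corollary}\label{cor:Z}
For every \Cs{} $A$ one has $\RR(A\otimes\cZ)\le1$. If $\RR(A)=0$, then
$\RR(A\otimes\cZ)=0$ if and only if no quotient of $A$ has a non-zero elementary
ideal.
\end{corollary}

\begin{proof}
The algebra $A\otimes\cZ$ is pure, which gives the first statement. If a quotient
of $A$ has a non-zero elementary ideal, then $\cZ$ is a hereditary sub-\Cs{} of a
quotient of $A\otimes\cZ$, and so $\RR(A\otimes\cZ)\ne0$.

Suppose that $\RR(A)=0$ and that there are no such ideals. Then $\Cu(A)$ is almost
divisible by \cite[Theorem~9.1]{TV}, and $A$ has (PT) by
Lemma~\ref{lm:necessary}. We verify condition (iii) of Theorem~\ref{thm:main} for
$A\otimes\cZ$. Since $\cZ$ is simple and nuclear, $I\mapsto I\otimes\cZ$ is an
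isomorphism of ideal lattices, compatible with quotients. The unital map
$\mathbb C\to\cZ$ is a $KK$-equivalence, \cite{JS}. Hence $A\otimes\cZ$ is
$K_0$-liftable and its primitive ideal space has a basis of compact-open sets.
Moreover, each non-zero compact ideal in its stabilization is generated by
$f\otimes1$ with $f$ as in Definition~\ref{def:P}, and the corresponding corner is
$C\otimes\cZ$.

The closure of the image of $K_0(C\otimes\cZ)$ in $\Aff(\QT(C\otimes\cZ))$
contains the span of the functions $\tau\mapsto\tau(a\otimes1)$, with $a\in C$
self-adjoint. It remains to see that these functions separate points. Let $Q$ be
the universal UHF-algebra. For any unital \Cs{} $E$, restriction
$\QT(E\otimes Q)\to\QT(E)$ is bijective, by Remark~\ref{rem:qt} and the continuity
of the functor $\Cu$, \cite{CEI,ERS}. Two quasitraces on $C\otimes\cZ$ that agree
on $C$ thus extend to $C\otimes\cZ\otimes Q$. The extensions coincide because
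$\cZ\otimes Q\cong Q$, \cite{JS}.
\end{proof}

\begin{example}[Sharpness]
Condition (iii) lists three obstructions to real rank zero, and each of them can
occur alone in a pure \Cs. The algebra $C([0,1])\otimes\cO_2$ is $K_0$-liftable
and has no non-zero compact ideal other than itself, with no quasitraces, but its
primitive ideal space has no basis of compact-open sets. The extensions of
Kirchberg algebras with non-zero map $K_0(B)\to K_1(I)$ in \cite[Example~4.8]{PR}
fail only $K_0$-liftability. They also show that an algebraic Cuntz semigroup is
not enough for real rank zero, as was observed by Thiel, see \cite{STW}. For $\cZ$
only the density condition fails. All these algebras have real rank one.

Divisibility cannot be dropped from the upper bound: $C([0,1]^2)$ has real rank
two, while its Cuntz semigroup consists of the lower semicontinuous functions
$[0,1]^2\to\{0,1,\dots,\infty\}$, \cite{Rob}, and so is almost unperforated.
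\end{example}

\begin{remark}[The role of comparison]
We do not know whether (i) and (ii) in Theorem~\ref{thm:main} are equivalent for
all \Cs s. In the proof of that equivalence, almost unperforation is used only
once, to conclude that $2[p_k]\le[e]$ in Proposition~\ref{prop:room}. It is
therefore enough to assume it for classes of projections. By \cite{CEI}, the
equivalence also holds for \Cs s of stable rank one.
\end{remark}

\end{document}
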